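\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\proc}[1]{\medbreak\noindent\textit{#1}\ }
\newcommand{\ep}{\hfill$\Box$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A H\"ormander theorem for random perturbations\\ with fractal noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, under a bracket condition, noise of arbitrarily small positive dimension produces smooth densities. For a generic diffeomorphism of a closed manifold, perturbed along one generic vector field, every noise law with a H\"older distribution function gives $C^r$ transition densities after finitely many steps. There are then finitely many ergodic invariant measures, all with $C^\infty$ densities, and they account for every initial distribution. For real analytic families we characterize exactly when this smoothing occurs. For the Cat Map it occurs along every non-constant analytic unit vector field.
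\end{abstract}

\section*{Introduction.}

A random perturbation of a diffeomorphism of a closed manifold $M$ is usually modeled by a family of diffeomorphisms $f_t$ and a law $\nu$ on the parameter. At each step a new $t$ is drawn from $\nu$, and the point $x$ moves to $f_t(x)$. If the transition probabilities $P(\cdot|x)$ have regular densities, the long-term behavior is well understood. There are finitely many ergodic invariant measures, they have densities, and they describe all initial conditions; see for example \cite{ZH}. One would like to know how little noise is needed for this picture.

Yarmola \cite{Y1,Y2} studied rank one perturbations, in which $f(x)$ is displaced along a single vector field by a uniformly distributed amount. She showed that all invariant measures are absolutely continuous if every point ``acquires density'', and that this is generic for two classes of Anosov diffeomorphisms \cite{Y1}. She also showed that some hypothesis is needed: a rank one perturbation of the Cat Map can drive all initial distributions onto a line segment \cite{Y2}. Density is acquired there one dimension at a time, as a curve is spread into a surface, and so on. The analytic counterpart of this mechanism is the theorem of Christ, Nagel, Stein and Wainger \cite{CNSW}. It says that averaging over a family of diffeomorphisms against a smooth density gains derivatives under a condition of H\"ormander type.

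The mechanism depends on $\nu$ having a density. If $\nu$ is a Cantor measure of dimension $10^{-6}$, no curve is ever filled. Transversality does not help, since sums of any number of independent random variables of positive dimension may all be singular. This leads to the following question.

\emph{Suppose the noise is degenerate in both ways: it acts in one direction only, and its law is singular, of very small dimension. Can the dynamics still turn it into a smooth density, and what are the obstructions?}

We show that it can. The condition is H\"ormander's with the vector fields themselves left out: their \emph{brackets} must span the tangent space (Theorem \ref{thm:main}). No hyperbolicity or volume preservation is assumed, and $\nu$ need not have Fourier decay or any self-similarity. We only ask that its distribution function be H\"older, which is also necessary for bounded transition densities. The bracket condition holds for generic rank one perturbations (Theorem \ref{thm:generic}). For real analytic families, all H\"older laws are as good as the uniform law unless the system has an affine factor, which is possible only if $M$ fibers over the circle (Theorem \ref{thm:analytic}). For the Cat Map the answer is explicit (Theorem \ref{thm:cat}).

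The closest earlier results concern finite-dimensional Lie groups. Starting from Bourgain's sum-product theorem \cite{B} and the method of Bourgain and Gamburd \cite{BG}, it was shown that products of non-degenerate fractal sets and measures gain dimension in simple groups \cite{LS,S}. He and de Saxc\'e \cite{HS} extended the product theorem to perfect groups and showed that perfectness is needed. Our condition is an analogue of perfectness. However, generic vector fields generate an infinite-dimensional Lie algebra, to which those theorems do not apply. For nonlinear maps, absolutely continuous invariant measures under singular noise were obtained by Brown, Lee, Obata and Ruan \cite{BLOR1,BLOR2}, DeWitt and Dolgopyat \cite{DD}, and B\'enard and Zhang \cite{BZ}. These works allow finitely supported noise, which we do not. On the other hand, they require expansion and closeness to a volume preserving system, and they give densities of low regularity. To our knowledge, no smoothing theorem for general H\"older noise was known outside the setting of Lie groups.

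\section{General Idea.}

\subsection{Settings.}

Let $M$ be a closed connected Riemannian manifold of dimension $d\geq1$, with Riemannian measure $m$ and $L^2$ Sobolev spaces $H^s$. Smooth means $C^\infty$ and analytic means real analytic. For a family of maps these words refer to the parameter and the point jointly.

Let $f_t$, $t\in\R$, be a smooth family of diffeomorphisms and $\nu$ a probability measure on $\R$. We write $\F$ for the Markov chain with $P(E|x)=\nu\{t:f_t(x)\in E\}$. It acts on measures by $\F_*\mu=\int (f_t)_*\mu\,d\nu(t)$, and a probability measure $\mu$ is \emph{invariant} if $\F_*\mu=\mu$. The \emph{rank one perturbation of $f$ along $V$} is the family $f_t=\varphi_t\circ f$, where $\varphi_t$ is the flow of the vector field $V$. Following \cite{Y1}, a point $x$ \emph{acquires density} if some $P^n(\cdot|x)$ has a non-zero absolutely continuous part.

\proc{Definition.}
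Let $0<\alpha\leq1$. An \emph{$\alpha$-H\"older law} is a compactly supported probability measure $\nu$ on $\R$ such that $\nu(J)\leq C|J|^\alpha$ for some $C$ and all intervals $J$. A \emph{H\"older law} is an $\alpha$-H\"older law for some $\alpha$. The family $f_t$ is \emph{regularizing} if for every H\"older law and every $r$ there is $N$ such that
$$P^N(dy|x)=p_N(x,y)\,dm(y)\quad\text{with }p_N\in C^r(M\times M).$$

\proc{Remark.}
No larger class of compactly supported laws is possible. The measure $P^N(\cdot|x)$ gives mass at least $\nu(J)^N$ to a ball of radius $O(|J|)$. If it has a bounded density, then $\nu(J)\leq C|J|^{d/N}$.
\medbreak

The classical theory of Markov chains gives the following consequences of the definition.

\begin{prop}\label{prop:stat}
Let $f_t$ be regularizing and let $\nu$ be a H\"older law.
\begin{enumerate}
\item Every invariant measure has a $C^\infty$ density, and only finitely many are ergodic.
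\item There are $p\geq1$ and $\theta<1$ such that, for every probability measure $\mu$ and every $r$, the densities of $\frac1p\sum_{i=0}^{p-1}\F_*^{j+i}\mu$ converge in $C^r$ to an invariant density, at rate $O(\theta^j)$.
\item If $f_t$ is topologically mixing for some $t\in\supp\nu$, then the invariant measure is unique and one can take $p=1$.
\end{enumerate}
\end{prop}

\subsection{Perturbations with H\"older noise}

For a smooth family of diffeomorphisms $\Phi_t$, $t\in\R^n$, define vector fields
$$X_i^t(x)=(D_x\Phi_t)^{-1}\,\partial_{t_i}\Phi_t(x),\qquad 1\leq i\leq n.$$
The main example is the \emph{$n$-step family} $\Phi_t=f_{t_n}\circ\dots\circ f_{t_1}$. There $X_i^t$ depends only on $t_1,\dots,t_i$.

\proc{Definition.}
Let $\g$ be the Lie algebra generated by a set of vector fields. The set satisfies (H) at $x$ if the values at $x$ of the fields in $\g$ span $T_xM$. It satisfies (H$'$) at $x$ if the values at $x$ of the fields in $[\g,\g]$ span $T_xM$.

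\begin{theo}\label{thm:main}
Let $\Phi_t$, $t\in\R^n$, be a smooth family of diffeomorphisms of $M$. Let $\chi\in C_c^\infty(\R^n\times M)$ and write $\chi_t=\chi(t,\cdot)$. Assume one of the following:
\begin{itemize}
\item[(i)] $X_1^t,\dots,X_n^t$ satisfy (H$'$) at $x$ for every $(t,x)\in\supp\chi$;
\item[(ii)] $M$ and $\Phi_t$ are analytic, and for every $x$ there is $t$ such that $X_1^t,\dots,X_n^t$ satisfy (H$'$) at $x$.
\end{itemize}
Then for every $\alpha$ there is $\delta>0$ such that, for all $\alpha$-H\"older laws $\nu_1,\dots,\nu_n$, the operator
$$Tu=\int(\chi_tu)\circ\Phi_t^{-1}\,d\nu_1(t_1)\cdots d\nu_n(t_n)$$
is bounded from $H^s$ to $H^{s+\delta}$ for every $s\in\R$.

In particular, $f_t$ is regularizing if one of its $n$-step families satisfies (H$'$) for all $(t,x)$, or satisfies (ii).
\end{theo}

The next theorem applies to an open and dense set of diffeomorphisms $f$, which includes all Anosov diffeomorphisms.

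\begin{theo}\label{thm:generic}
Let $f$ be a smooth diffeomorphism with finitely many fixed points, at none of which $Df$ is the identity. Then for a $C^\infty$ open and dense set of vector fields $V$, the rank one perturbation of $f$ along $V$ is regularizing.
\end{theo}

The set of vector fields does not depend on the law or on the size of the noise. For analytic families we can say exactly when regularization fails.

\proc{Definition.}
An \emph{affine factor} of an analytic family $f_t$ is a finite-dimensional space $\Omega\neq0$ of closed analytic $1$-forms such that the non-zero elements of $\Omega$ vanish nowhere and $f_t^*\Omega=\Omega$ for all $t$.
\medbreak

The primitives of these forms give a submersion of the universal cover of $M$ to a vector space, under which the $f_t$ become affine maps with a common linear part.

\begin{theo}\label{thm:analytic}
Let $M$ and $f_t$ be analytic. The following are equivalent.
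\begin{enumerate}
\item The family $f_t$ is regularizing.
\item For every H\"older law, every point acquires density.
\item For the uniform law on $[0,1]$ every point acquires density, and there is no affine factor.
\end{enumerate}
\end{theo}

By Tischler's theorem \cite{Ti}, an affine factor can exist only if $M$ fibers over the circle. In particular there is none if $M$ has non-zero Euler characteristic or if $H^1(M;\R)=0$.

\begin{theo}\label{thm:cat}
Let $f$ be the Cat Map $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and let $V$ be an analytic unit vector field on $\T^2=\R^2/\Z^2$. The rank one perturbation of $f$ along $V$ is regularizing if and only if $V$ is not constant.
\end{theo}

For example, let $V(x,y)=(\cos2\pi x,\sin2\pi x)$, and let $\nu$ be the natural measure on a self-similar Cantor set containing $0$, however thin and short. Then every initial distribution converges exponentially fast to one invariant measure with a $C^\infty$ density.

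The mechanism is as follows. Moving along $k$ vector fields for times $t_1,\dots,t_k$ and forming a commutator produces a motion along their bracket for time $t_1\cdots t_k$. Composing such motions adds the times. Sums of long enough products of fractal sets contain intervals, so fractal noise behaves like continuous noise along long brackets. Condition (H$'$) guarantees that long brackets point in all directions. The difficulty is that a commutator uses each $t_i$ several times, which independent noise never does. We get around this by showing that a failure of smoothing would create an approximate group, inside which commutators can be formed freely.

Section 2 carries this out for maps near the identity and a single long bracket. Section 3 assembles the local estimates and proves the statements above.

\section{Local Analysis}

For a vector field $X$ put $D_X=X+\frac12\dv X$, and for a diffeomorphism $\psi$ put $U_\psi v=(\Jac\psi)^{1/2}\,v\circ\psi$. The operator $U_\psi$ is unitary on complex $L^2(m)$, whose norm we denote by $\|\cdot\|$. If $\psi$ is the time one map of $X$, then $U_\psi=e^{D_X}$. Also $U_\psi^{-1}D_XU_\psi=D_{\psi_*X}$ for every $\psi$ and $X$. For a word $I=(i_0,\dots,i_k)$ we write $X_I=[X_{i_0},[X_{i_1},\dots,X_{i_k}]\cdots]$.

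\subsection{Assumptions.}

Let $\Psi_s$, $s\in\R^n$, be a smooth family of diffeomorphisms with $\Psi_0=\mathrm{id}$, and let $X_i=\partial_{s_i}\Psi_s|_{s=0}$. Fix $\alpha\in(0,1]$, a word $I=(i_0,\dots,i_k)$ and an integer $R$. Let $h$ be small, with $1/h$ an integer, and put $\rho=h^{2/R}$. We assume:
\begin{itemize}
\item (A1) $\sigma=\sigma_1\times\dots\times\sigma_n$, where the $\sigma_i$ are probability measures on $[0,1]$ with $\sigma_i(J)\leq\rho^{-3}|J|^\alpha$ for all intervals $J$.
\item (A2) $u=hD_{X_I}w$, where $w$ is smooth and $\|w\|_{H^j}\leq h^{-j}$ for $j=0,1,2$.
\end{itemize}
Thus $u$ oscillates at wavelength about $h$ in the direction of $X_I$.

\begin{prop}\label{prop:local}
For every $\alpha$ there is $k_1$ with the following property. If $k\geq k_1$ and $R$ is large enough in terms of $\alpha$ and $k$, then there are $C,\epsilon>0$ such that (A1) and (A2) imply
$$\Big\|\int u\circ\Psi_{\rho t}\,d\sigma(t)\Big\|\leq Ch^\epsilon .$$
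The constants are uniform if $\Psi$ depends smoothly on a further parameter in a compact set.
\end{prop}

\proc{Idea of Proof.}
Up to errors much smaller than $h$, the maps $\Psi_{\rho t}$ multiply as in a nilpotent group. If the estimate fails, polynomial growth gives an approximate subgroup $\A$ such that the matrix coefficient of $u$ is large on a large part of a translate of $\A$. By the sum-product theorem, a bounded power of $\A$ follows the flow of a field close to $X_{(i_1,\dots,i_k)}$. This flow and the motion along $X_{i_0}$ fail to commute in the direction $X_I$, which forces the matrix coefficient to be small.
\medbreak

Throughout the section, constants and the word ``bounded'' are independent of $h,\sigma,w$ and the further parameter, and $h$ is as small as needed. An estimate $O(\cdot)$ for vector fields holds in every $C^j$ norm. We write $O_1(\eta)$ for an operator $H^1\to L^2$ of norm $O(\eta)$. Dividing $w$ by a constant, we may assume that $\|u\|\leq1$ and $\|u\|_{H^1}\leq1/h$.

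\subsection{A nilpotent model}

We use nilpotent approximation as in \cite{RS,CNSW}. The Taylor series of $v\mapsto v\circ\Psi_s$ at $s=0$ is an automorphism of the algebra $C^\infty(M)[[s]]$ which equals the identity at $s=0$. Its logarithm is a derivation. So the series equals $\exp(\sum_{a\neq0}s^aX_a)$ for some vector fields $X_a$ indexed by multi-indices $a$. For the $i$th unit multi-index, $X_a=X_i$.

Take the free Lie algebra on symbols $e_a$, $1\leq|a|\leq R$, graded by $\deg e_a=|a|$, and let $\n$ be its quotient by the terms of degree greater than $R$. We write $e_1,\dots,e_n$ for the generators of degree one, and $\n'$ for the span of the terms of degree at least two. Let $\N$ be the simply connected group of $\n$. Let $\pi$ be the linear map that sends a bracket monomial of degree $j\leq R$ in the $e_a$ to $\rho^j$ times the same monomial in the $X_a$. Define
$$U(\exp Y)=e^{D_{\pi Y}}\quad(Y\in\n),\qquad g(t)=\exp\Big(\sum_at^ae_a\Big)\in\N .$$
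Each $U(g)$ is unitary, and $U(g^{-1})=U(g)^*$. For bounded $g$ the $U(g)$ are uniformly bounded on $H^1$.

\begin{lemma}\label{lem:model}
For bounded $g,g',Y,Y'$ and $t\in[0,1]^n$,
$$U(g)U(g')=U(gg')+O_1(h^2),\qquad U_{\Psi_{\rho t}}=U(g(t))+O_1(h^2),$$
and $U(\exp Y)=U(\exp Y')+O_1(|Y-Y'|)$.
\end{lemma}

\proc{Proof.}
If $\psi$ and $\psi'$ are $C^1$-close to the identity, then
\begin{equation}\label{eq:compare}
U_\psi=U_{\psi'}+O_1(\dist_{C^1}(\psi,\psi')).
\end{equation}
To see this, join $\psi(x)$ to $\psi'(x)$ by short geodesics and integrate $\nabla v$ along them. The intermediate maps are diffeomorphisms with Jacobian near $1$. The last claim of the lemma follows from (\ref{eq:compare}).

In each of the first two claims, both sides come from diffeomorphisms that depend smoothly on all parameters, including $\rho$ near $0$. Composition with the time one map of $\pi Y$ has Taylor series $\exp(\pi Y)$ in $\rho$, and $\pi[Y,Y']\equiv[\pi Y,\pi Y']$ modulo $\rho^{R+1}$. By the Campbell--Hausdorff formula and the definition of the $X_a$, the two diffeomorphisms agree to order $R$ in $\rho$. Their $C^1$ distance is therefore $O(\rho^{R+1})=O(h^2)$. \ep\medbreak

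We have $u\circ\Psi_{\rho t}=U(g(t))u+O(\rho+h)$ in $L^2$. Rounding each $t_i$ down to a multiple of $h^2$ changes $U(g(t))u$ by $O(h)$. So it suffices to bound $\int U(g(t))u\,d\sigma$ under the assumption, made from now on, that
\begin{equation}\label{eq:round}
\supp\sigma_i\subset h^2\Z\cap[0,1],\qquad \sigma_i(J)\leq2\rho^{-3}|J|^\alpha\quad\text{for }|J|\geq h^2 .
\end{equation}

\subsection{An approximate group}

We use the weighted Balog--Szemer\'edi--Gowers theorem in the following form \cite[Chapter 4]{T}. There is an absolute constant $C_0$ with the following property. Let $\mu$ be a finitely supported symmetric probability measure on a group, let $K\geq2$, and suppose $\|\mu*\mu\|_2\geq\|\mu\|_2/K$. Then there are a finite symmetric set $\A\ni1$ and an element $x$ such that $\A^2$ is covered by $K^{C_0}$ left translates of $\A$, and
$$|\A|\leq K^{C_0}\|\mu\|_2^{-2},\qquad\mu(x\A)\geq K^{-C_0}.$$

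The next proof combines the flattening argument of \cite{BG} with the iteration used for the asymmetric Balog--Szemer\'edi--Gowers theorem \cite[section 2.6]{TV}. See \cite{Mu} for a version of the latter for group actions.

\begin{lemma}\label{lem:group}
For every $\gamma\in(0,1)$ there is $\epsilon>0$ such that the following holds. If $\|\int U(g(t))u\,d\sigma\|\geq2h^\epsilon$, then there are a finite symmetric set $\A\subset\N$ containing $1$, elements $x,x'\in\N$ and a bounded set $S\subset x\A$ such that
\begin{itemize}
\item[(a)] $|\A^L|\leq h^{-L\gamma}|\A|$ for all $L\geq1$;
\item[(b)] $|S|\geq h^\gamma|\A|$, and $|\langle U(g)u,u\rangle|\geq h^\gamma$ for $g\in S$;
\item[(c)] $\sigma\{t:g(t)\in x'\A\}\geq h^\gamma$.
\end{itemize}
\end{lemma}

\proc{Proof.}
Put $\gamma'=\gamma/(3C_0+1)$ and $Q=R\dim\n$. Choose an integer $j_*>2Q/\gamma'$, and let $\epsilon=3^{-j_*-1}\gamma'/2$ and $\theta_j=h^{3^j\epsilon}$. We construct probability measures $\mu_0,\dots,\mu_{j_*+1}$ on $\N$ and vectors $v_j$ of norm at most $1$ such that $|\langle U(g)u,v_j\rangle|\geq\theta_j$ on $\supp\mu_j$.

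By hypothesis, there is a unit vector $v_0$ for which $|\langle U(g(t))u,v_0\rangle|$ has mean at least $2\theta_0$. This function is at most $1$, so it is at least $\theta_0$ with probability at least $\theta_0$. Let $\mu_0$ be the law of $g(t)$ conditioned on this event.

Given $\mu_j$, there are unimodular numbers $c(g)$ with $\|\int c(g)U(g)u\,d\mu_j\|\geq\theta_j$. Squaring and using Lemma \ref{lem:model}, we get
$$\iint|\langle U(g^{-1}g')u,u\rangle|\,d\mu_j(g)\,d\mu_j(g')\geq\theta_j^2-O(h)\geq2\theta_{j+1}.$$
Let $\mu_{j+1}$ be the law of $g^{-1}g'$ conditioned on the integrand being at least $\theta_{j+1}$, and let $v_{j+1}=u$. This event has probability at least $\theta_{j+1}$, and $\mu_{j+1}$ is symmetric.

An element of $\supp\mu_j$ is a product of $2^j$ elements $g(t)^{\pm1}$. In a basis of bracket monomials, the coordinates of its logarithm are polynomials in the $t$'s of degree at most $R$ with rational coefficients. By (\ref{eq:round}) they are bounded and lie in $q_j^{-1}h^{2R}\Z$, where the integer $q_j$ does not depend on $h$. Hence $|\supp\mu_j|=O(h^{-2Q})$, and $\|\mu_j\|_2\geq ch^Q$ for some $c>0$.

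Suppose that $\|\mu_j*\mu_j\|_2<h^{\gamma'}\|\mu_j\|_2$ for all $1\leq j\leq j_*$. Since $\theta_{j+1}\geq h^{\gamma'/2}$, we get $\|\mu_{j+1}\|_2\leq h^{\gamma'/2}\|\mu_j\|_2$. Then $\|\mu_{j_*+1}\|_2\leq h^{j_*\gamma'/2}$, which contradicts the lower bound. So the theorem quoted above applies to some $\mu_j$ with $K=h^{-\gamma'}$. It gives $\A$ and $x$, and (a) holds. For $S=x\A\cap\supp\mu_j$, the Cauchy--Schwarz inequality gives
$$|S|\geq\mu_j(x\A)^2\|\mu_j\|_2^{-2}\geq h^{3C_0\gamma'}|\A|,$$
and (b) follows. Finally, by construction $\max_y\mu_{i-1}(y\A)\geq\theta_i\max_y\mu_i(y\A)$. So some set $\{t:g(t)\in x'\A\}$ has $\sigma$-measure at least $\theta_0\cdots\theta_jh^{C_0\gamma'}\geq h^\gamma$. \ep\medbreak

\subsection{Flowing along a long bracket}

We first record two lemmas that do not involve the dynamics. The first is a standard consequence of Bourgain's theorem on multiplicative convolutions \cite{B}. We quote that theorem in a form which follows from the main result of Orponen, de Saxc\'e and Shmerkin \cite{OSS}. Let $z_1,\dots,z_{k_0}$ be independent random variables in $[-1,1]$ whose laws $\varpi$ satisfy $\iint|z-z'|^{-\beta}d\varpi\,d\varpi\leq C_1$, where $0<\beta<1$ and $k_0\beta>1$. Then
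\begin{equation}\label{eq:bourgain}
|\E\, e^{i\xi z_1\cdots z_{k_0}}|\leq C|\xi|^{-\tau},
\end{equation}
where $C,\tau>0$ depend only on $k_0,\beta,C_1$.

\begin{lemma}\label{lem:sumprod}
There are $k_0,L_0$ and $c_1>0$, depending only on $\alpha$, with the following property. Let $\varpi_1,\dots,\varpi_{k_0}$ be probability measures on $[0,1]$ such that
\begin{equation}\label{eq:frost}
\varpi_l(J)\leq|J|^{\alpha/2}\quad\text{for all intervals with }|J|\geq h .
\end{equation}
Then every number in $[-c_1,c_1]$ is within $O(h)$ of a sum of $L_0$ terms of the form $\pm z_1\cdots z_{k_0}$ with $z_l\in\supp\varpi_l$.
\end{lemma}

\proc{Proof.}
Replace a variable $z$ of law $\varpi_l$ by $(1-h)z+hz'$, where $z'$ is independent and uniform on $[0,1]$. This moves it by at most $h$. The new law gives mass at most $4|J|^{\alpha/2}$ to every interval $J$, so (\ref{eq:bourgain}) applies with $\beta=\alpha/4$ and $k_0>4/\alpha$. Let $L_0\geq3/\tau$ be even, and take the alternating sum of $L_0$ independent copies of the product. Its characteristic function is non-negative, is at least $(\cos1)^{L_0}$ on $[-1,1]$, and is $O(|\xi|^{-3})$. So its density is bounded below at $0$ and has bounded derivative. It is therefore positive on an interval $[-c_1,c_1]$. \ep\medbreak

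The second lemma is a classical fact due to Mal'cev.

\begin{lemma}\label{lem:word}
There are an integer $q\geq1$ and a group word $\omega$ in $k$ letters, depending only on $k$ and $R$, such that for all $Y_1,\dots,Y_k\in\n$,
$$\omega(\exp Y_1,\dots,\exp Y_k)=\exp\big(q[Y_1,[Y_2,\dots,Y_k]\cdots]\big).$$
\end{lemma}

\proc{Proof.}
It is enough to work in the free nilpotent group of step $R$ on $Y_1,\dots,Y_k$. We show by induction on $R$ that for every rational Lie polynomial $Y$, some $\exp(qY)$ is a word in the $\exp Y_l$. The case of step $R-1$ gives $\exp(qY)=\omega\exp Y'$, where $Y'$ is a rational combination of brackets of length $R$. These brackets are central, and their exponentials are iterated group commutators. Now take a power that clears the denominators in $Y'$. \ep\medbreak

We can now fix the constants. Let
$$B=6/\alpha,\qquad c_0=\frac1{4Bk_0},$$
and choose $k_1>k_0$ with $(1-1/B)^{k_1-k_0}\leq c_0/8$. Given $k\geq k_1$, put $\kappa=c_0/(8Bk)$. Let $R>k$ be so large that
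$$\rho^k\geq h^{c_0/16},\qquad\rho^3\geq h^{\kappa/3}.$$
In the next two lemmas, $\A$ is a symmetric set satisfying (c) of Lemma \ref{lem:group} with $\gamma\leq\kappa/3$.

\begin{lemma}\label{lem:zoom}
Let $1\leq i\leq n$ and $h^{1/B}\leq a\leq h^\kappa$. There are a number $\lambda\in[a^B,a]$, a bounded vector $y\in e_i+\n'$, and a finitely supported probability measure $\varpi$ on $[0,1]$ satisfying (\ref{eq:frost}), such that:
\begin{itemize}
\item $\exp(\lambda y)\in\A^2$;
\item for each $z\in\supp\varpi$ there is a bounded $y'\in\n'$ with $\exp(\lambda zy+\lambda^2y')\in\A^2$.
\end{itemize}
\end{lemma}

\proc{Proof.}
Let $E=\{t:g(t)\in x'\A\}$. By (c) and Fubini's theorem, some line parallel to the $i$th axis meets $E$ in a set of $\sigma_i$-measure at least $h^\gamma$. Let $\sigma'$ be $\sigma_i$ conditioned on this set, and let $g_i(t)$, $t\in[0,1]$, be the restriction of $g$ to the line. By (\ref{eq:round}),
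$$\sigma'(J)\leq h^{-\kappa}|J|^\alpha\leq a^{-1}|J|^\alpha\quad\text{for }|J|\geq h^2.$$
We can write $g_i(t')^{-1}g_i(t)=\exp((t-t')y(t',t))$, where $y(t',t)$ is a polynomial with bounded coefficients and values in $e_i+\n'$. This element lies in $\A^2$ when $t,t'\in\supp\sigma'$.

Among closed intervals $J$ with $h^2\leq|J|\leq a$, let $[t',t'']$ maximize $\sigma'(J)|J|^{-\alpha/2}$, and put $\lambda=t''-t'$. Some interval of length $a$ has mass at least $a/2$, so the maximum is at least $a^2$. It is also at most $a^{-1}\lambda^{\alpha/2}$. Hence $\lambda\geq a^B\geq h$. Both $t'$ and $t''$ lie in $\supp\sigma'$, since otherwise the interval could be shortened.

Let $\varpi$ be the law of $z=(t-t')/\lambda$, where $t$ has law $\sigma'$ conditioned on $[t',t'']$. Maximality gives (\ref{eq:frost}), because $\lambda h\geq h^2$. Take $y=y(t',t'')$. The last claim holds because $y(t',t)-y$ lies in $\n'$ and is $O(\lambda)$ for $t\in[t',t'']$. \ep\medbreak

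\begin{lemma}\label{lem:flow}
There are an integer $L_1$, depending only on $\alpha,k,R$, and a vector field $Z=X_{(i_1,\dots,i_k)}+O(\rho)$ with the following property. For each $|s|\leq h^{1-c_0/4}$ there is a bounded $b_s\in\A^{L_1}$ such that
$$U(b_s)=e^{sD_Z}+O_1(h^{1+c_0/4}).$$
\end{lemma}

\proc{Proof.}
For $l=1,\dots,k$ we apply Lemma \ref{lem:zoom} with $i=i_l$ and $a=a_l$, obtaining $\lambda_l,y_l,\varpi_l$. The first $k_0$ letters will feed Lemma \ref{lem:sumprod}. The others only serve to bring $\Lambda=\lambda_1\cdots\lambda_k$ slightly above $h$.

Take $a_l=h^{c_0}$ for $l\leq k_0$. Define $p_l$ by $\lambda_1\cdots\lambda_l=h^{1-c_0/2-p_l}$. Since $\lambda_1\cdots\lambda_{k_0}\geq h^{1/4}$, we have $0\leq p_{k_0}\leq1$. For $l>k_0$ take $a_l=h^{\max(\kappa,\,p_{l-1}/B)}$. If $p_{l-1}\geq B\kappa$, then $0\leq p_l\leq(1-1/B)p_{l-1}$. Otherwise $p_{l-1}-B\kappa\leq p_l\leq p_{l-1}$. By the choice of $k_1$ and $\kappa$ it follows that $|p_k|\leq c_0/8$, that is,
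$$h^{1-3c_0/8}\leq\Lambda\leq h^{1-5c_0/8}.$$

Put $y=[y_1,[y_2,\dots,y_k]\cdots]$ and $Z=\rho^{-k}\pi y$. Since $y_l\in e_{i_l}+\n'$, the field $Z$ has the required form. Substitute into the word of Lemma \ref{lem:word} the elements $\exp(\lambda_lz_ly_l+\lambda_l^2y_l')$ for $l\leq k_0$, and $\exp(\lambda_ly_l)$ for $l>k_0$. As $\lambda_l\leq h^{c_0}$ for $l\leq k_0$, a fixed power of $\A$ contains an element
$$\exp\big(q\Lambda(z_1\cdots z_{k_0}\,y+O(h^{c_0}))\big)$$
for every choice of $z_l\in\supp\varpi_l$. When we multiply $L_0$ such elements or their inverses, the logarithms add up to an error $O(\Lambda^2)=O(\Lambda h^{c_0})$. By Lemma \ref{lem:sumprod}, a fixed power $\A^{L_1}$ therefore contains an element $\exp(q\Lambda\zeta y+O(\Lambda h^{c_0}))$ for each $|\zeta|\leq c_1$.

Its image under $U$ is $e^{sD_Z}+O_1(h^{1+3c_0/8})$, where $s=q\Lambda\rho^k\zeta$. Since $\Lambda\rho^k\geq h^{1-5c_0/16}$, these $s$ cover the required range. \ep\medbreak

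\subsection{Decay of matrix coefficients}

The next lemma is a form of the uncertainty principle. Averaging along $Z$ resolves the spectrum of $D_Z$, while the motion along $X$ shifts that spectrum.

\begin{lemma}\label{lem:up}
Let $X,Z$ be bounded vector fields, $W=[X,Z]$, and $u'=hD_Ww$ with $w$ as in (A2). Let $h^{1/4}\leq\ell\leq\rho$ and $\eta=h\ell^{-3/2}$. Let $t$ be a random variable with finitely many values in $[0,\ell]$, which falls in any interval of length $\ell^{3/2}$ with probability at most $\beta$. Let $Y_t=tX+O(\ell^2)$ be vector fields. Let $s$ be independent of $t$, with density $\eta^{-1}(1-|s|/\eta)$ on $[-\eta,\eta]$. Then for $\|v\|\leq1$,
$$\E\,|\langle e^{sD_Z}e^{D_{Y_t}}u',v\rangle|^2\leq C(\beta+\ell)^{1/2}.$$
\end{lemma}

\proc{Proof.}
The function $K(\zeta)=\E e^{is\zeta}$ is even, and $0\leq K(\zeta)\leq C(1+\eta^2\zeta^2)^{-1}$. By the spectral theorem we may regard $e^{sD_Z}$ as multiplication by $e^{is\zeta(p)}$ on some $L^2$ space. For any vector $v'$,
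\begin{align*}
\E_s|\langle e^{sD_Z}v',v\rangle|^2
&=\iint K(\zeta(p)-\zeta(p'))\,v'(p)\overline{v(p)}\;\overline{v'(p')}v(p')\,dp\,dp'\\
&\leq\iint K(\zeta(p)-\zeta(p'))\,|v'(p)|^2|v(p')|^2\,dp\,dp'\\
&=\E_s\,\langle e^{sD_Z}v',v'\rangle\,\overline{\langle e^{sD_Z}v,v\rangle}.
\end{align*}
The middle step uses $2|ab|\leq|a|^2+|b|^2$ and the symmetry in $p,p'$.

Take $v'=e^{D_{Y_t}}u'$. Then $\langle e^{sD_Z}v',v'\rangle=\langle e^{sD_{Z_t}}u',u'\rangle$, where $Z_t=Z-tW+O(\ell^2)$ is the image of $Z$ under the time one map of $Y_t$. By (\ref{eq:compare}),
$$e^{sD_{Z_t}}=e^{sD_Z}e^{-stD_W}+O_1(\eta\ell^2+\eta^2).$$
Here $\eta^2\leq\eta\ell^2=h\ell^{1/2}$, and $\|u'\|_{H^1}=O(1/h)$. Averaging over $t$, we see that the quantity to be estimated is at most
$$C\,\E_s\|\E_te^{-stD_W}u'\|+C\ell^{1/2}.$$

Let $\varsigma$ be the spectral measure of $w$ for $-iD_W$, and let $t'$ be an independent copy of $t$. Then
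$$\E_s\|\E_te^{-stD_W}u'\|^2=\int\E K((t-t')\zeta)\,(h\zeta)^2\,d\varsigma(\zeta).$$
An interval of length $1/(\eta|\zeta|)=\ell^{3/2}/|h\zeta|$ contains $t$ with probability at most $\beta(1+|h\zeta|^{-1})$. By the decay of $K$, it follows that $\E K((t-t')\zeta)\leq C\beta(1+|h\zeta|^{-1})$. So the integral is at most $C\beta(\|w\|^2+\|u'\|^2)\leq C\beta$. \ep\medbreak

\proc{Proof of Prop. \ref{prop:local}.}
Put $L=L_1+2$, and choose $\gamma\leq\kappa/3$ with $(L+4)\gamma<\alpha/(4R)$. This is possible because $L_1$ does not depend on $\gamma$. Let $\epsilon$ be given by Lemma \ref{lem:group}. It suffices to prove that $\|\int U(g(t))u\,d\sigma\|<2h^\epsilon$. Suppose not, and let $\A,x,S$ be as in that lemma.

Apply Lemma \ref{lem:zoom} with $i=i_0$ and $a=h^{c_0/(12B)}$, obtaining $\lambda,y,\varpi$. Put $X=\rho^{-1}\pi y=X_{i_0}+O(\rho)$ and $\ell=\rho\lambda$. Let $t=\ell z$, where $z$ has law $\varpi$. For each value of $t$ we have a bounded $b'_t\in\A^2$ with $U(b'_t)=e^{D_{Y_t}}$. Here $Y_t=tX+O(\ell^2)$, because $\pi y'=O(\rho^2)$ for bounded $y'\in\n'$.

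We have $h^{c_0/6}\leq\ell\leq\rho$, and hence $\eta=h\ell^{-3/2}\leq h^{1-c_0/4}$. So Lemma \ref{lem:flow} provides $Z$ and $b_s$ for $|s|\leq\eta$. As $\A$ is finite, $b_s$ can be chosen measurably. By (\ref{eq:frost}), Lemma \ref{lem:up} applies with $\beta=\ell^{\alpha/4}$. Since $[X,Z]=X_I+O(\rho)$, we have $\|u-u'\|=O(\rho)$. The random element $b=b_sb'_t$ of $\A^L$ therefore satisfies $U(b)u=e^{sD_Z}e^{D_{Y_t}}u'+O(\rho)$, and
\begin{equation}\label{eq:small}
\E|\langle U(b)u,v\rangle|^2\leq C\rho^{\alpha/8}=Ch^{\alpha/(4R)}\quad\text{for all }\|v\|\leq1 .
\end{equation}

On the other hand, $Sb^{-1}\subset x\A^{L+1}$ for every value of $b$. So the probabilities of the events $\{gb\in S\}$, summed over $g\in x\A^{L+1}$, add up to $|S|$. By (a) and (b), one of these events has probability at least $h^{(L+2)\gamma}$. The corresponding $g$ is bounded, since $S$ and $b$ are. On this event, Lemma \ref{lem:model} gives $|\langle U(b)u,U(g)^*u\rangle|\geq h^\gamma-O(h)$. Thus for $v=U(g)^*u$ the left side of (\ref{eq:small}) is at least $\frac12h^{(L+4)\gamma}$. For small $h$ this contradicts the choice of $\gamma$. \ep\medbreak

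\section{Global Analysis}

\subsection{Smoothing}

Proposition \ref{prop:local} concerns long brackets only. Under (H$'$) they are enough.

\begin{lemma}\label{lem:long}
If $X_1,\dots,X_n$ satisfy (H$'$) at $x$, then for every $k$ the vectors $X_I(x)$, with $I$ of length at least $k$, span $T_xM$.
\end{lemma}

\proc{Proof.}
Let $\g_k$ be the span of these $X_I$. It is the $k$th term of the lower central series of $\g$. Let $\mathfrak h$ be the subalgebra of fields in $\g$ that vanish at $x$. By (H$'$), $\g=\mathfrak h+\g_2$. If $\g=\mathfrak h+\g_k$, then $\g_2=[\mathfrak h+\g_k,\mathfrak h+\g_k]\subset\mathfrak h+\g_{k+1}$, and so $\g=\mathfrak h+\g_{k+1}$. Hence $\g_k$ and $\g$ take the same values at $x$ for all $k$. \ep\medbreak

\begin{lemma}\label{lem:sub}
Let $G$ be smooth on $\R^n\times M$, with $G(\cdot,x)$ analytic and not identically zero for each $x$. Let $Q_0\subset\R^n$ be a compact box. There is $c>0$ such that for every product $\nu$ of $\alpha$-H\"older laws, uniformly in $x$,
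$$\nu\{t\in Q_0:|G(t,x)|\leq\vartheta\}=O(\vartheta^c).$$
\end{lemma}

\proc{Proof.}
By compactness there is $p$ such that $\max_{|a|\leq p}|\partial_t^aG|$ is bounded below on $Q_0\times M$. Put $b=1+2/\alpha$ and $\vartheta_j=\vartheta^{b^{-j}}$. Let $\vartheta$ be small and $|G(t,x)|\leq\vartheta$. Take $a$ of least order with $|\partial_t^aG(t,x)|>\vartheta_{|a|}$. Then $j=|a|$ lies between $1$ and $p$, and for some $i$ and some derivative $F$ of $G$ of order $j-1$,
$$|F(t,x)|\leq\vartheta_j^b,\qquad|\partial_{t_i}F(t,x)|>\vartheta_j.$$
Cut a segment of $Q_0$ parallel to the $i$th axis into $O(1/\vartheta_j)$ intervals, on each of which $\partial_{t_i}F$ varies by at most $\vartheta_j/2$. In each interval the two inequalities define a set of diameter $O(\vartheta_j^{2/\alpha})$, and hence of $\nu_i$-measure $O(\vartheta_j^2)$. Summing over the intervals and over $j,i,F$, and using Fubini's theorem, we get the bound $O(\vartheta_p)$. \ep\medbreak

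\proc{Proof of Theorem \ref{thm:main}.}
Let $\nu=\nu_1\times\dots\times\nu_n$. For a finite set $\mathcal I$ of words of length greater than $k_1$, let $\Gamma_t(x)$ be the endomorphism $\sum_{I\in\mathcal I}\langle\cdot,X_I^t(x)\rangle X_I^t(x)$ of $T_xM$, and put $G(t,x)=\det\Gamma_t(x)\geq0$. By Lemma \ref{lem:long} and compactness we can choose $\mathcal I$ so that $G>0$ on $\supp\chi$ in case (i), and so that Lemma \ref{lem:sub} applies to $G$ in case (ii).

Let $Q_0$ be a box whose interior contains the projection of $\supp\chi$ to $\R^n$. For $\tau\in Q_0$ put $\Psi^\tau_s=\Phi_{\tau+s}^{-1}\circ\Phi_\tau$. Then $\partial_{s_i}\Psi_s^\tau|_{s=0}=-X_i^\tau$, and the sign affects brackets only by a sign. Fix $R$ and $\epsilon\leq1$ such that Proposition \ref{prop:local} holds for these families and all $I\in\mathcal I$.

Let $h=2^{-j}$ be small, and let $u$ be a unit vector of $L^2$ in the spectral subspace of $-\Delta$ for $[h^{-2},4h^{-2})$. We claim that
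\begin{equation}\label{eq:dyadic}
\|Tu\|\leq Ch^{\delta_0},
\end{equation}
where $\delta_0>0$ depends on the laws only through $\alpha$.

Partition $\R^n$ into cubes $Q=\tau+[0,\rho)^n$, $\tau\in\rho\Z^n$, and consider those on which $\chi$ is not identically zero. The cubes whose $i$th side has $\nu_i$-measure less than $\rho^2$ for some $i$ have total mass $O(\rho)$, and we discard them. On each remaining cube, the normalized restriction of $\nu$, rescaled to $[0,1]^n$, is a measure $\sigma_Q$ satisfying (A1). Since $\chi_t=\chi_\tau+O(\rho)$ on $Q$,
\begin{equation}\label{eq:cubes}
\|Tu\|\leq C\sum_Q\nu(Q)\Big\|\int(\chi_\tau u)\circ\Psi^\tau_{\rho t}\,d\sigma_Q(t)\Big\|+C\rho .
\end{equation}

Let $\vartheta=h^{\min(\epsilon/4,\,1/R)}$. Take a smooth $\phi:\R\to[0,1]$ equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Split $\chi_\tau=\chi'_\tau+\chi''_\tau$, where $\chi'_\tau=\chi_\tau\,\phi(G(\tau,\cdot)/\vartheta)$. In case (i), $\chi''_\tau=0$ for small $h$. In case (ii), $\chi''_\tau(x)\neq0$ implies $G(t,x)\leq2\vartheta$ for all $t\in Q$. Lemma \ref{lem:sub} then gives $\sum_Q\nu(Q)\|\chi''_\tau u\|^2=O(\vartheta^c)$. So the functions $\chi''_\tau u$ contribute $O(\vartheta^{c/2})$ to (\ref{eq:cubes}).

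For the other part, write $u=\dv\nabla v$ with $\|v\|_{H^l}\leq Ch^{2-l}$ for $l\leq3$, and define
$$w_I=h^{-1}\chi'_\tau\,\langle\Gamma_\tau^{-1}\nabla v,X_I^\tau\rangle .$$
The $C^2$ norm of $\chi'_\tau\Gamma_\tau^{-1}$ is $O(\vartheta^{-3})$, so $\|w_I\|_{H^l}\leq C\vartheta^{-3}h^{-l}$ for $l=0,1,2$. We have $\chi'_\tau\nabla v=h\sum_Iw_IX_I^\tau$. Taking the divergence gives, in $L^2$,
$$\chi'_\tau u=\sum_{I\in\mathcal I}hD_{X_I^\tau}w_I+O(h\vartheta^{-3}).$$
By Proposition \ref{prop:local}, the functions $\chi'_\tau u$ contribute $O(\vartheta^{-3}h^\epsilon)=O(h^{\epsilon/4})$ to (\ref{eq:cubes}). This proves (\ref{eq:dyadic}).

Summing over $j$ shows that $T$ is bounded from $H^{-\delta_0/2}$ to $L^2$. It is also bounded on every $H^s$. Interpolating at the midpoint, we find that $T:H^s\to H^{s+\delta}$ is bounded for all $s$, with $\delta=\delta_0/4$.

For the last assertion, take $\chi_t=1/\Jac\Phi_t$ for $t$ in the support of the product law. Then $T$ is the action of $\F_*^n$ on densities, and by duality on distributions. Given $s$, some power $\F_*^N$ thus maps $H^{-s}$ to $H^s$. If $s$ is large in terms of $r$, the map $x\mapsto\delta_x$ is $C^r$ with values in $H^{-s}$, and $H^s\subset C^r(M)$. Hence $P^N(\cdot|x)=\F_*^N\delta_x$ has a density in $C^r(M\times M)$. \ep\medbreak

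\subsection{Invariant measures}

\proc{Proof of Prop. \ref{prop:stat}.}
For every $r$, some $\F_*^N$ is bounded from finite signed measures to $C^r$ densities. So every measure invariant under a power of $\F$ has a $C^\infty$ density. A bounded transition density implies Doeblin's condition. By Doeblin's theorem \cite[Chapter V, section 5]{D}, there are finitely many ergodic invariant measures, and there is $p$ such that $\F_*^{pj}\mu$ converges in total variation, exponentially fast and uniformly in $\mu$. Applying $\F_*^N$ and averaging over a period gives the first two statements.

Suppose that $f_t$ is topologically mixing and $t\in\supp\nu$. Let $\psi$ be the smooth density of an $\F^p$-invariant measure. By invariance and continuity, $f_t^p$ maps the open set $\{\psi>0\}$ into itself, so this set is dense. Hence no two $\F^p$-invariant measures are mutually singular, and there is only one. It is the limit of $\F_*^{pj+i}\mu$ for every $i$. \ep\medbreak

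\subsection{Generic vector fields}

We write $f^*V=(Df)^{-1}V\circ f$. Away from the fixed points, the next argument is the one used by Lobry \cite{L} for generic pairs of vector fields.

\proc{Proof of Theorem \ref{thm:generic}.}
Put $W=f^*V$. For the two-step family, $X_1^t$ and $X_2^t$ are the pull-backs of $V$ and $W$ by $\varphi_{t_1}\circ f$. By Theorem \ref{thm:main} it suffices that $V,W$ satisfy (H$'$) everywhere. Having (H$'$) on a given compact set is an open condition on $V$. The complement of the fixed points is a countable union of compact sets. By Baire's theorem, it therefore suffices to prove density for a compact set $K$ without fixed points, and for a single fixed point.

\textbf{A compact set without fixed points.}
Consider pairs of $2d$-jets of vector fields $V,W$ at a point $x$. Suppose $V(x)\neq0$. In coordinates where $V=\partial_1$ we have $(\ad V)^jW=\partial_1^jW$. So the map sending the pair of jets to $((\ad V)^jW(x))_{1\leq j\leq2d}$ is a submersion there. The $d\times2d$ matrices of rank less than $d$ form a finite union of submanifolds of codimension at least $d+1$. The same holds with $V$ and $W$ exchanged, and the condition $V(x)=W(x)=0$ has codimension $2d$. Thus (H$'$) holds outside a finite union $\Sigma$ of submanifolds of codimension greater than $d$ in the bundle of pairs of jets.

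If $f(x)\neq x$, the jets of $V$ and $f^*V$ at $x$ can be prescribed independently. By compactness, one finite-dimensional space of vector fields realizes all pairs of jets at all $x$ near $K$. By the parametric transversality theorem, almost every perturbation of $V$ in this space avoids $\Sigma$ over $K$.

\textbf{A fixed point $x$.}
Linear independence of $d$ given brackets at $x$ is the non-vanishing of a polynomial in a finite jet of $V$. So it is enough to find one $V$ that works. Let $L=D_xf$ and $v=V(x)\neq0$, and use coordinates at $x$. For $j\geq2$ and $Q=D^jV(x)$,
$$(\ad V)^jW(x)=L^{-1}Q(Lv,\dots,Lv)-Q(v,\dots,v,L^{-1}v)+\cdots,$$
where the omitted terms involve only derivatives of $V$ of order less than $j$.

If $L$ is not scalar, choose $v$ and a linear form $\xi$ with $\xi(v)=0$ and $\xi(Lv)=1$. For $Q=\xi^{\otimes j}e$ the displayed terms equal $L^{-1}e$, which is an arbitrary vector. If $L=a\cdot\mathrm{id}$, they equal $(a^{j-1}-a^{-1})Q(v,\dots,v)$. This is arbitrary for odd $j$, because $a\neq1$. In both cases we can choose $D^jV(x)$ successively for $j=3,5,\dots,2d+1$ so that these $d$ brackets form a basis. \ep\medbreak

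\subsection{Analytic families}

For a set $\mathcal X$ of analytic vector fields, let $\Omega(\mathcal X)$ be the space of closed analytic $1$-forms $\theta$ such that $\theta(X)$ is constant for every $X\in\mathcal X$. This space measures the difference between (H) and (H$'$).

\begin{lemma}\label{lem:forms}
Suppose that $\mathcal X$ generates $\g$ and satisfies (H) everywhere. For every $x$, evaluation at $x$ is an isomorphism from $\Omega(\mathcal X)$ onto the annihilator of $\{Y(x):Y\in[\g,\g]\}$.
\end{lemma}

\proc{Proof.}
A closed form satisfies $\theta([X,Y])=X\theta(Y)-Y\theta(X)$. So each $\theta\in\Omega(\mathcal X)$ is constant on every field of $\g$ and zero on $[\g,\g]$. If $\theta$ vanishes at $x$, all these constants are zero, and $\theta=0$ by (H).

Conversely, let $\xi$ belong to the annihilator, and put $c(X)=\xi(X(x))$ for $X\in\g$. Let $E$ be the set of $y$ for which some covector $\theta_y$ satisfies $\theta_y(X(y))=c(X)$ for all $X\in\g$. Such a covector is unique, and $x\in E$.

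Near any point, choose a frame $Y_1,\dots,Y_d\in\g$, and define an analytic form $\theta$ by $\theta(Y_a)=c(Y_a)$. Locally, $E$ is the common zero set of the functions $F_X=\theta(X)-c(X)$, so $E$ is closed. Since $c$ vanishes on brackets, $d\theta(Y_a,Y_b)=-F_{[Y_a,Y_b]}$. Writing $X=\sum_b\phi_bY_b$ and computing $d\theta(Y_a,X)$ in two ways, we get
$$Y_aF_X=F_{[Y_a,X]}-\sum_b\phi_bF_{[Y_a,Y_b]}.$$
So the ideal generated by the $F_X$ is closed under differentiation. At a point of $E$ all $F_X$ thus vanish to infinite order, and hence on the connected domain of the frame. Therefore $E$ is open, and $E=M$. The local forms fit together to a closed form in $\Omega(\mathcal X)$ with value $\xi$ at $x$. \ep\medbreak

\begin{lemma}\label{lem:singular}
If an analytic family has an affine factor, there is a H\"older law for which $P^n(\cdot|x)$ is singular for all $n$ and $x$.
\end{lemma}

\proc{Proof.}
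A form without zeros on a closed manifold is not exact, so $\Omega$ embeds in the cohomology $H^1(M;\R)$. The $f_t$ are isotopic. Hence $f_t^*|_\Omega$ does not depend on $t$, and it is annihilated by a monic integer polynomial, namely the characteristic polynomial of the action on cohomology.

Take $\theta\neq0$ in $\Omega$, and put $\theta_j=(f_0^*)^j\theta$. Lift the family to the universal cover, and let $F_j$ be a primitive of $\theta_j$ there. Then $F_j\circ f_t=F_{j+1}+b_j(t)$ for analytic functions $b_j$, and
\begin{equation}\label{eq:affine}
F_0(\Phi_t(x))=F_n(x)+\sum_{i=1}^nb_{n-i}(t_i).
\end{equation}
The derivatives $b_j'(t)=\theta_j(\partial_tf_t(x))$ satisfy a monic integer recurrence in $j$. So they generate a free abelian group of finite rank $q$. If $q=0$, the right side of (\ref{eq:affine}) does not depend on $t$, and any law works because $F_0$ has no critical points.

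Otherwise choose $\beta=(\beta_1,\dots,\beta_q)$ so that $\beta_1',\dots,\beta_q'$ is a basis of this group. Each non-trivial integer combination of the $\beta_l$ has isolated critical points. By the Riemann--Lebesgue lemma, $\psi(N\beta(t))\to1$ weak-$*$ in $L^\infty[0,1]$ as $N\to\infty$, for every continuous probability density $\psi$ on $\T^q$. Let $\psi_j$ be such a density supported within $1/j$ of $0$. Put $p_0=\mathbf 1_{[0,1]}$ and $p_j(t)=p_{j-1}(t)\psi_j(N_j\beta(t))$, where the integer $N_j$ is so large that
$$\Big|\int_J(p_j-p_{j-1})\,dt\Big|\leq4^{-j}|J|^{1/2}\quad\text{for all intervals }J.$$
This is possible because the integrand is bounded independently of $N_j$, and the integrals tend to $0$ uniformly in $J$. The measures $p_j\,dt$ converge to a non-zero measure. Its normalization $\nu$ is a $\frac12$-H\"older law, and $\dist(N_j\beta(t),\Z^q)\leq1/j$ on $\supp\nu$ for every $j$.

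For $t_i\in\supp\nu$, the number (\ref{eq:affine}) therefore lies in a fixed translate of the set of $y$ with $\dist(N_jy,\Z)\leq C_n/j$ for all $j$. This set is null. Since $F_0$ has no critical points, $P^n(\cdot|x)$ is singular. \ep\medbreak

\proc{Proof of Theorem \ref{thm:analytic}.}
The first statement implies the second, and the second implies the third by Lemma \ref{lem:singular}. Assume the third.

By Sard's theorem, for each $x$ there are $n$ and $t$ such that $X_1^t(x),\dots,X_n^t(x)$ span $T_xM$. By compactness one value $n=n_0$ works for all $x$. For each $x$, the $t\in\R^{n_0}$ for which these vectors do not span form an analytic set of dimension at most $n_0-1$.

Let $N=(d+1)n_0$, and divide $t\in\R^N$ into $d+1$ blocks. The fields $X_i^t$ belonging to a block are the pull-backs, by the preceding maps, of the fields of the $n_0$-step family of that block. So if $X_1^t(x),\dots,X_N^t(x)$ do not span, each block is exceptional for the point reached from $x$ by the preceding blocks. Adding the dimensions of the successive fibers, we see that such pairs $(x,t)$ lie in an analytic set of dimension at most $d+(d+1)(n_0-1)=N-1$. Its projection to $\R^N$ is null. Thus for $n\geq N$ and almost every $t\in\R^n$, the fields $X_1^t,\dots,X_n^t$ span at every point of $M$.

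Let $\Omega_n(t)=\Omega(\{X_1^t,\dots,X_n^t\})$. The rank of the brackets at a given point of $M$ takes its maximal value for almost every $t$, by analyticity. By Lemma \ref{lem:forms}, $\dim\Omega_n(t)$ is thus almost everywhere equal to a constant $q_n\leq d$, which is non-increasing in $n$. If some $q_n=0$, then there is $t$ for which (H$'$) holds everywhere. In that case $f_t$ is regularizing by Theorem \ref{thm:main}(ii).

Otherwise choose $n$ with $q_n\geq1$ minimal. For $t\in\R^j$ and $t'\in\R^n$, let $t''$ consist of the first $n$ coordinates of $(t,t')$. The space $\Omega_{j+n}(t,t')$ is contained in both $\Omega_n(t'')$ and $\Phi_t^*\Omega_n(t')$. The three dimensions agree almost everywhere, so
$$\Omega_n(t'')=\Phi_t^*\Omega_n(t')\quad\text{for almost every }(t,t').$$
For $j=n$ we have $t''=t$, and Fubini's theorem shows that $\Omega_n(t')$ is almost everywhere equal to a fixed space $\Omega$. For $j=1$ we then get $f_t^*\Omega=\Omega$ for almost every $t$, and by continuity for all $t$. The non-zero elements of $\Omega$ vanish nowhere, by Lemma \ref{lem:forms}. So $\Omega$ is an affine factor, contrary to assumption. \ep\medbreak

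\subsection{The Cat Map}

\proc{Proof of Theorem \ref{thm:cat}.}
If $V$ is constant, the constant $1$-forms are an affine factor, and Lemma \ref{lem:singular} applies. Suppose that $V$ is not constant, and let $\mathcal X=\{(f^j)^*V:j\in\Z\}$.

Let $\Sigma$ be the set where $\mathcal X$ fails (H). It is invariant under $f$. It is also invariant under the flow of $V$, since the rank of a Lie algebra of analytic vector fields is constant along their integral curves \cite{N}. If $\Sigma=\T^2$, then $V$ and $f^*V$ are everywhere parallel. At every periodic point $V$ is then one of the four unit eigenvectors of the matrix. As periodic points are dense, $V$ would be constant. So $\Sigma$ lies in the zero set of a non-zero analytic function, and has finite length. If it were not empty, it would contain an arc of an integral curve of $V$. The images of this arc under $f^j$, $j\in\Z$, have unbounded length, which is impossible. Hence (H) holds everywhere.

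The space $\Omega(\mathcal X)$ is invariant under $f^*$, and by Lemma \ref{lem:forms} it embeds in $H^1(\T^2;\R)$. Suppose it is not zero. Then it contains a form $\theta\neq0$ with $f^*\theta=a\theta$, where $a=(3\pm\sqrt5)/2$. Write $\theta=\theta_0+dF$ with $\theta_0$ constant. Then $F\circ f-aF$ is constant. Since $F\circ f$ and $F$ have the same oscillation, $F$ is constant. So $\theta_0\neq0$ and $\theta_0(V)$ is constant. The unit field $V$ then takes at most two values, and is constant. This contradiction shows that $\Omega(\mathcal X)=0$.

By Lemma \ref{lem:forms}, $\mathcal X$ satisfies (H$'$) everywhere. By compactness a finite subset of $\mathcal X$ does, and after pulling back by a power of $f$ we may take it to be $f^*V,\dots,(f^n)^*V$. These are the fields $X_i^t$ of the $n$-step family at $t=0$. Theorem \ref{thm:main}(ii) completes the proof. \ep\medbreak

\end{document}
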